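\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bD{\mathbb{D}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\BBH{\mathrm{BBH}}
\def\GL{\operatorname{GL}}
\def\im{\operatorname{Im}}
\def\Hom{\operatorname{Hom}}
\def\gr{\operatorname{gr}}
\def\e{\mathbf{e}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Minimal compactifications of Calabi--Yau moduli]{Morrison's minimal compactification of Calabi--Yau moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge-theoretic part of Morrison's minimal compactification conjecture in every dimension. First, we show that a maximally unipotent boundary point of a moduli space of polarized Calabi--Yau manifolds has a largest cone of convergence, and that monodromy acts on the rational closure of this convex cone with a rational polyhedral fundamental domain. Second, we construct a partial compactification of the moduli space with finitely many distinguished points. Each is the Satake--Baily--Borel cusp of the tube domain over such a cone, and every maximally unipotent point maps to one of them. The proofs use Fourier expansions of sections of powers of the Hodge bundle, and do not assume that a mirror manifold exists.
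\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Minimal compactifications}
Let $\cM$ be a connected component of the moduli stack of polarized Calabi--Yau manifolds of dimension $n\geq2$. Let $M$ be its coarse space and $r\geq 1$ its dimension. A \emph{maximally unipotent point}, or large complex structure limit, is a map $\phi:(\Delta^*)^r\to\cM$ along which the Hodge structure degenerates as much as possible (Definition~\ref{def:mum}). The logarithms of its monodromies span a simplicial cone $\sigma$. Ratios of periods give \emph{canonical coordinates}, which identify the punctured polydisk with part of the tube domain over $\sigma$, modulo a lattice.

The cone $\sigma$ is not intrinsic to $M$, since blowing up the boundary subdivides it. Mirror symmetry predicts that $\sigma$ is one piece of the K\"ahler cone of another Calabi--Yau manifold. This led Morrison to his \emph{minimal compactification conjecture} \cite{Mor93}. It asks for a partial compactification of $M$ with finitely many distinguished maximally unipotent points. Near each of them the space should be a Satake--Baily--Borel cusp in the sense of Looijenga: the quotient of a tube domain over a convex cone by a group of affine transformations, completed in the minimal way. The cone should be the K\"ahler cone of a mirror manifold, and the linear part of the group should be its automorphism group.

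Our first main result constructs the cones, the groups and the compactification from $M$ alone.

\begin{thm}\label{thm:main}
There is a normal analytic space $\widehat M$ containing $M$ as a dense Zariski open subset, and finitely many points $p_1,\dots,p_\kappa\in\widehat M\setminus M$, with the following properties.
\begin{enumerate}
\item The germ $(\widehat M,p_j)$ is the Satake--Baily--Borel cusp of the tube domain over a nondegenerate open convex cone $K_j$, modulo an affine group of polyhedral type. The linear coordinates of the tube domain are canonical coordinates.
\item After shrinking the polydisk, every maximally unipotent point $\phi$ extends to a holomorphic map $\Delta^r\to\widehat M$ sending $0$ to some $p_j$. Every $p_j$ occurs in this way.
\item In (2), $K_j$ is the largest cone of convergence of $\phi$, as in Theorem~\ref{thm:cone}.
\end{enumerate}
\end{thm}

Part (3) is essential, because a single normal crossing point is already a cusp for the cone $\sigma$.

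Theorem~\ref{thm:main} is the part of Morrison's conjecture that concerns the moduli space. We do not prove the part that belongs to the mirror symmetry conjecture: we construct no mirror manifolds, and we do not identify our groups with automorphism groups. As in Morrison's formulation, the compactification is only partial.

\subsection{The cone of a maximally unipotent point}
Let $S\to M$ be a level cover as in \S\ref{sec:moduli}, and let $\phi$ be a maximally unipotent point of $S$. In canonical coordinates $t$, the normalized holomorphic $n$-form has an expansion
\[
\Omega(t)=\exp(N(t))\,a(t),\qquad a(t)=\sum_m a_m e^{2\pi i\pair mt}.
\]
Here $N(t)$ is nilpotent and linear in $t$. For an open convex cone $C\supset\sigma^\circ$, let $C^\vee$ be the closed dual cone. We call $C$ a \emph{cone of convergence} if
\begin{itemize}
\item the exponents $m$ of $a$ lie in $C^\vee$, and
\item every rational function on $S$ pulls back to a quotient of two convergent Fourier series with exponents in $C^\vee$.
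\end{itemize}
In other words, the periods and the inverse mirror map both continue to the tube domain over $C$. Let $\Gamma$ be the group of affine symmetries of the expansions (Definition~\ref{def:equiv}), and $\Gamma_0$ its linear part. Write $C_+$ for the convex hull of the rational points of $\overline C$.

Our second main result is an analogue of the cone conjecture on the complex moduli side.

\begin{thm}\label{thm:cone}
Let $\phi$ be a maximally unipotent point of $S$.
\begin{enumerate}
\item There is a largest cone of convergence $K$. It contains no line, and the weight filtration of $N(v)$ is the same for all $v\in K$.
\item Let $\overline S$ be any smooth projective compactification of $S$ with simple normal crossing boundary. Then $\phi$ is equivalent to a maximally unipotent normal crossing point of $\overline S$. The monodromy cones of the finitely many such points equivalent to $\phi$ lie in $K_+$, and their $\Gamma_0$-translates cover $K$.
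\item The group $\Gamma_0$ has a rational polyhedral fundamental domain on $K_+$.
\end{enumerate}
\end{thm}

\subsubsection{Computing the cone}
Under a Torelli hypothesis, $K$ can be read off from the periods.

\begin{thm}\label{thm:formula}
Suppose that $n\leq4$, and that the period map of $S$, taken modulo its monodromy group, is generically injective. Let $C_a$ be the interior of the set of $v$ with $\pair mv\geq0$ for all exponents $m$ of $a$. Let $W$ be the weight filtration of $\phi$. Then $K$ is the connected component containing $\sigma^\circ$ of
\[
\{v\in C_a : \text{the weight filtration of $N(v)$ is $W$}\}.
\]
\end{thm}

For $n=2$ the series $a$ is constant, and $K$ is the positive cone of a classical zero-dimensional cusp. For $n=3$ the nonzero exponents of $a$ are the instanton degrees of the prepotential. The condition on $N(v)$ then says that the cubic term of the prepotential and its Hessian do not vanish at $v$. So in the situation of Theorem~\ref{thm:formula}, if $\phi$ has a mirror threefold, then $K$ contains its K\"ahler cone.

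\subsubsection{Past work}
For Hermitian symmetric domains, the cusps are those of Baily--Borel \cite{BB66}, and the reduction theory is due to Ash \cite{AMRT}. Looijenga extended both to arbitrary cones of polyhedral type \cite{Loo85,Loo03,Loo14}. Maximally unipotent points and their canonical coordinates are due to Morrison \cite{Mor93}; see also Deligne \cite{Del97}. Batyrev made a related prediction about the cusps of Calabi--Yau moduli spaces \cite[Conj.~13.0.2]{Bat}. Hosono--Takagi \cite{HT} glued monodromy cones in explicit families and compared the result with the movable cone of the mirror.

Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} constructed a projective compactification $M^{\BBH}$ on which the Hodge bundle is ample; see also \cite{HLS}. This compactification and its extension property are the main global input below. Completions of period maps by nilpotent orbits were constructed by Deng--Tsimerman \cite{DT}, and shown to be projective for suitable choices by Liu--Shen \cite{LS}. Those completions depend on subdivisions of the local monodromy cones. Here the issue is the opposite one, of assembling the local cones into one convex cone. We know of no earlier general result of this kind outside the Hermitian symmetric case.

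\subsection{Proof outline}
The classical theory starts from a cone and shows that the Fourier coefficients of modular forms are supported in its dual. We reverse this and use the coefficients to define the cone.
\begin{enumerate}
\item We expand $\Omega$, and the sections of a very ample power of the Hodge bundle, at $\phi$. Let $K$ be the open dual of their exponents. It is convex by construction, and the series continue $\phi$ to a map $\Phi$ on a tube domain containing a translate of the tube over $K$. A version of Koecher's principle shows that $K$ is maximal.
\item Along a general direction in $K$, each series is a monomial times a unit. Hence $\Phi$ has a limit in $\overline S$. Monodromy forces this limit to be one of finitely many normal crossing points. Together with the Siegel property, this gives Theorem~\ref{thm:cone}.
\item Using the fundamental domain, we show that two points far out in the tube with the same image carry the same weight filtration. They then differ by an element of $\Gamma$. This lets us glue the cusp to the moduli space.
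\end{enumerate}

\subsection{Paper outline}
In \S2 we state the results we use from Hodge theory and convex geometry. In \S3 we construct $K$ and prove Theorem~\ref{thm:formula}. We prove Theorem~\ref{thm:cone} in \S4 and Theorem~\ref{thm:main} in \S5.

\subsection*{Notation}
\begin{itemize}
\item A Calabi--Yau manifold is a smooth complex projective variety with trivial canonical bundle and $h^{p,0}=0$ for $0<p<n$.
\item We write $\e(x)=e^{2\pi ix}$. Polydisks are shrunk about the origin without comment.
\item For a lattice $L$ and $B\subset L_\bR$, the tube over $B$ is $\cT(B)=\{t\in L_\bC:\im t\in B\}$. The interior of a cone $\tau$ is $\tau^\circ$.
\item Weight filtrations are centered at $n$.
\end{itemize}

\section{Preliminaries}

\subsection{Moduli spaces and modular forms}\label{sec:moduli}
Let $V$ be the smallest rational subvariation of the primitive middle cohomology that contains the Hodge line $F^n$. We give it the induced lattice and polarization $Q$. By unobstructedness and local Torelli, $\cM$ is smooth and the Kodaira--Spencer map
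\begin{equation}\label{eq:KS}
T_\cM\longrightarrow\Hom(F^n,F^{n-1}V/F^n)
\end{equation}
is an isomorphism.

Let $S$ be the coarse space of a connected component of the cover of $\cM$ that trivializes $V_\bZ/3V_\bZ$. An automorphism preserving the level structure acts trivially on $V$. By \eqref{eq:KS} it then acts trivially on the deformation space. So $S$ is smooth, and $V$ descends to $S$ with neat monodromy. In particular, the local monodromies are unipotent and $-1$ is not a monodromy operator. A finite group $G$ acts on $(S,V)$ with $M=S/G$.

\begin{thm}[{\cite[Cor.~1.8 and Thm.~5.5]{BFMT}}]\label{thm:BBH}
There is a normal projective compactification $M^{\BBH}$ of $M$ on which a power $(F^n)^{\otimes k}$ extends to an ample line bundle $\cO(k)$. Every holomorphic map $(\Delta^*)^c\to\cM$ extends to a holomorphic map $\Delta^c\to M^{\BBH}$, and $\cO(k)$ pulls back to the Schmid extension of $(F^n)^{\otimes k}$.
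\end{thm}

Let $Y$ be the normalization of $M^{\BBH}$ in the function field of $S$. It is finite over $M^{\BBH}$, so it has the same extension property for maps to $S$. Fix an even $k$ such that $\cO_Y(k)$ is very ample. A \emph{modular form} will mean an element of $H^0(Y,\cO_Y(k))$.

\subsection{Degenerations}
Consider a polarized variation on $(\Delta^*)^c$ with unipotent monodromies $\exp N_i$, and put $z_i=\e(w_i)$. We use the following standard facts.
\begin{enumerate}
\item[(H1)] The filtration $\exp(-\sum w_iN_i)F(w)$ extends holomorphically to $\Delta^c$ \cite{Sch73}. Its value at the origin is denoted $F_{\lim}$.
\item[(H2)] All positive combinations $N$ of the $N_i$ have the same weight filtration $W$. We have $N_iW_j\subset W_{j-2}$, and $(W,F_{\lim})$ is a mixed Hodge structure polarized by each such $N$ \cite{Sch73,CK82}.
\item[(H3)] Conversely, let $N_i$ be commuting real nilpotent infinitesimal isometries. Let $F(w)=\exp(\sum w_iN_i)\psi(z)$ be a horizontal map to the compact dual, with $\psi$ holomorphic on $\Delta^c$. Suppose that $(W,\psi(0))$ is a mixed Hodge structure polarized by all positive combinations of the $N_i$. Then $F$ is a polarized variation near the origin \cite[Thms.~2.3 and 2.8]{CK89}.
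\item[(H4)] A polarized variation with trivial monodromy on the complement of a nowhere dense closed analytic subset of a complex manifold extends across that subset \cite[\S9]{Gri70}, \cite[\S9]{GS69}.
\end{enumerate}
If $x$ is a point of a normal crossing compactification of $S$, we write $W^x$ for the filtration in (H2). It is a filtration by local systems on the part of $S$ near $x$.

\subsection{Cones and cusps}
Let $L$ be a lattice of rank $r$. Let $K\subset L_\bR$ be an open convex cone that contains no line, and let $\Gamma_0\subset\GL(L)$ preserve $K$. The pair $(K,\Gamma_0)$ is of \emph{polyhedral type} if $K\subset\Gamma_0\Pi$ for some rational polyhedral cone $\Pi\subset K_+$.

\begin{thm}[{\cite[Thm.~3.8, Prop.~4.1, Appl.~4.14]{Loo14}}]\label{thm:Loo}\leavevmode
\begin{enumerate}
\item (Siegel property.) For rational polyhedral cones $\Pi_1,\Pi_2\subset K_+$, there are only finitely many sets $\gamma\Pi_1\cap\Pi_2$ with $\gamma\in\Gamma_0$.
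\item If $(K,\Gamma_0)$ is of polyhedral type, then $\Gamma_0$ has a rational polyhedral fundamental domain on $K_+$. Moreover, the interior of $K^\vee$ is of polyhedral type for the dual action.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:support}
Suppose that $(K,\Gamma_0)$ is of polyhedral type, and let $v\in L\cap\partial K$. Then some nonzero $\xi\in L^\vee\cap K^\vee$ vanishes on $v$.
\end{lem}

\begin{proof}
Suppose not. Then $\pair\xi v\geq1$ for all nonzero $\xi\in L^\vee\cap K^\vee$. By Theorem~\ref{thm:Loo}(2), there are finitely many such vectors $\xi_j$ for which every $\eta$ in the interior of $K^\vee$ has the form $\gamma\sum b_j\xi_j$ with $\gamma\in\Gamma_0$ and $b_j\geq0$. It follows that $\sum b_j\leq\pair\eta v$. The vector $\xi_*=\sum\xi_j$ is interior to $K^\vee$.

Let $\rho(\eta)$ be the volume of $\{y\in K:\pair\eta y\leq1\}$. The function $\rho$ is $\Gamma_0$-invariant and homogeneous of degree $-r$. Since $\eta\leq(\sum b_j)\gamma\xi_*$ on $K$, we get
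\[
\rho(\eta)\geq\rho(\xi_*)\pair\eta v^{-r}.
\]
Choose a nonzero real $\eta_0\in K^\vee$ vanishing on $v$, and take $\eta=\eta_0+\epsilon\xi_*$. Then $\rho(\eta)\geq c\,\epsilon^{-r}$ for some $c>0$. But the region defining $\rho(\eta)$ has diameter $O(\epsilon^{-1})$ and lies in the slab $0\leq\eta_0\leq1$. So $\rho(\eta)=O(\epsilon^{1-r})$, a contradiction as $\epsilon\to0$.
\end{proof}

Now let $\Gamma\subset L\rtimes\GL(L)$ contain a finite index subgroup of $L$, and let $\Gamma_0$ be its linear part. We say that $\Gamma$ is of polyhedral type if $(K,\Gamma_0)$ is. The cusps in Morrison's conjecture are given by the following construction of Looijenga \cite{Loo85}, which is recalled in \cite[\S1]{Mor93}. We use it only in \S\ref{sec:glue}.

\begin{thm}[Looijenga]\label{thm:cusp}
If $\Gamma$ is of polyhedral type, then $\cT(K)/\Gamma$ is a dense Zariski open subset of a canonical normal analytic space with a distinguished point $\infty$. The images of the tubes $\cT(y+K)$, for $y\in K$, are the traces on $\cT(K)/\Gamma$ of a basis of neighborhoods of $\infty$.
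\end{thm}

The germ at $\infty$ is the \emph{Satake--Baily--Borel cusp}. The construction is usually stated for semidirect products. If $dL\subset\Gamma$, then the kernel of the action of $\Gamma$ on $L/dL$ is a semidirect product of finite index, so the general case is a finite quotient of that one.

\section{Fourier expansions}

\subsection{Canonical coordinates}
Let $\phi:(\Delta^*)^r\to S$ be holomorphic. Let $H$ be the lattice of flat sections of $V_\bZ$ on the universal cover. Let $N_1,\dots,N_r$ be the monodromy logarithms and $W$ the weight filtration.

\begin{defn}[Morrison]\label{def:mum}
The map $\phi$ is a \emph{maximally unipotent point} if $\dim W_0=\dim W_1=1$, $\dim W_2=r+1$, and the $r$ maps $N_i:W_2/W_0\to W_0$ are linearly independent.
\end{defn}

A map to $\cM$ lifts to $S$ after a substitution $z_i\mapsto z_i^d$. We call it maximally unipotent if the lift is.

Fix a maximally unipotent point $\phi$ and a generator $g_0$ of $W_0\cap H$. The space $\gr^W_{2n}$ is dual to $W_0$ and has type $(n,n)$. Hence $Q(g_0,\cdot)$ does not vanish on $F^n_{\lim}$. Let $\Omega$ be the generator of $F^n$ with $Q(g_0,\Omega)=1$.

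\begin{lem}\label{lem:irred}
The local system $V_\bC$ is irreducible. The Hodge lines over any nonempty open subset of the universal cover of $S$ span $H_\bC$.
\end{lem}

\begin{proof}
The local system $V_\bC$ is a direct sum of irreducible ones, and its isotypic components are complex subvariations \cite{Del87}. The filtration $W$ is the direct sum of the weight filtrations of the summands. So exactly one irreducible summand has $W_0\neq0$. This summand is therefore an isotypic component. It is generated by $g_0$, so it is defined over $\bQ$. It pairs nontrivially with the line $F^n$, so it contains $F^n$. By the definition of $V$, it is all of $V_\bC$.

By the identity theorem, the span of the Hodge lines over an open set equals their span over the whole cover. The latter is invariant under monodromy.
\end{proof}

Choose a complement $\Lambda$ to $\bZ g_0$ in $W_2\cap H$, and put $L=\Lambda^\vee$. We call $(g_0,\Lambda)$ a \emph{marking}, and from now on maximally unipotent points are marked. For $\omega\in H_\bC$ with $Q(g_0,\omega)=1$, set
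\[
t(\omega)=Q(\cdot,\omega)|_\Lambda\in L_\bC.
\]
Define $\ell_i\in L$ by $N_ig=-\ell_i(g)g_0$ for $g\in\Lambda$. The $\ell_i$ are a basis of $L_\bQ$. Put
\[
N\Big(\sum x_i\ell_i\Big)=\sum x_iN_i,\qquad \sigma=\sum\bR_{\geq0}\ell_i,\qquad L_\phi=\bigoplus\bZ\ell_i.
\]
Then $t(\exp(N(x))\omega)=t(\omega)+x$.

By (H1), $t(\Omega)=\sum (w_i+f_i(z))\ell_i$ with $f_i$ holomorphic at the origin. After replacing $z_i$ by $z_i\e(f_i(z))$, we may assume $t(\Omega)=\sum w_i\ell_i$. We use $t=t(\Omega)$ as the variable. These are the \emph{canonical coordinates}. Since $t$ is determined by the Hodge line, $\phi$ is \'etale.

By (H1) and Theorem~\ref{thm:BBH}, we have convergent expansions
\begin{equation}\label{eq:fourier}
\begin{gathered}
\Omega(t)=\exp(N(t))\,a(t),\qquad a(t)=\sum_m a_m\e(\pair mt),\\
\phi^*s=\hat s(t)\,\Omega(t)^{k},\qquad \hat s(t)=\sum_m c_m(s)\e(\pair mt),
\end{gathered}
\end{equation}
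for every modular form $s$. The sums run over $m\in\sigma^\vee\cap L_\phi^\vee$. Since $\cO_Y(k)$ is globally generated, we may choose $s_0$ with $c_0(s_0)\neq0$.

\begin{defn}\label{def:K}
Let $K$ be the interior of the set of $v\in L_\bR$ such that $\pair mv\geq0$ for every exponent $m$ occurring in $a$ or in some $\hat s$.
\end{defn}

Thus $K$ is an open convex cone containing $\sigma^\circ$. If it contained a line, then all $\hat s$, and hence $\phi$, would be constant in that direction. This is impossible since $\phi$ is \'etale.

\subsection{Continuation to the tube}
Let $B$ be the interior of the set of $y\in K$ such that all the series \eqref{eq:fourier} converge absolutely for $\im t=y$ and
\begin{equation}\label{eq:dominant}
\sum_{m\neq0}|c_m(s_0)|e^{-2\pi\pair my}<|c_0(s_0)|.
\end{equation}
The set $B$ is nonempty, open and convex, and $B+\overline K\subset B$. In particular, if $v\in K$ and $A\subset L_\bR$ is compact, then $A+Rv\subset B$ for all large $R$.

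Write $\cT=\cT(B)$. By \eqref{eq:dominant}, $\hat s_0$ has no zeros on $\cT$. So the functions $\hat s$ define a holomorphic map from $\cT$ to projective space which continues $\phi$. By the identity theorem it is a map
\[
\Phi:\cT\longrightarrow Y.
\]
Let $\cT^\circ=\Phi^{-1}(S)$. It is the complement of a nowhere dense analytic subset, so it is connected.

\begin{lem}\label{lem:trivial}
Let $U\subset L_\bC$ be a connected open set. Let $\Psi:U\to S$ and $\omega:U\to H_\bC$ be holomorphic, with $Q(g_0,\omega)=1$ and $t(\omega(t))=t$. Suppose that on some ball in $U$, the local system $\Psi^*V$ is identified with $H$ so that $\omega$ spans the Hodge line. Then this identification extends to $U$, the Hodge line is spanned by $\omega$ everywhere, and $\Psi$ is \'etale.
\end{lem}

\begin{proof}
The identification extends to the universal cover of $U$, and $\omega$ spans the Hodge line there by the identity theorem. The Hodge line determines $t$, so $\Psi$ is \'etale. By Lemma~\ref{lem:irred}, the values of $\omega$ span $H_\bC$.

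Each value $\omega(t)$ is an eigenvector of every monodromy operator of $\Psi^*V$. The eigenvalue is independent of $t$ because $U$ is connected. So the operator is a scalar, hence $\pm1$, and it is $1$ by neatness.
\end{proof}

\begin{prop}\label{prop:tube}
The map $\Phi$ is \'etale on $\cT^\circ$. There are flat identifications $\iota_t:H\to V_{\Phi(t)}$, for $t\in\cT^\circ$, under which $\Omega(t)$ spans the Hodge line. The resulting variation $F(t)$ extends to $\cT$ and satisfies $F(t+\ell)=\exp(N(\ell))F(t)$ for $\ell\in L_\phi$. For every $v\in K$, the weight filtration of $N(v)$ is $W$.
\end{prop}

\begin{proof}
The first two assertions follow from Lemma~\ref{lem:trivial}, and the extension from (H4). The transformation rule holds where $\phi$ is defined, hence everywhere.

Given $v\in K$, choose linearly independent $v_1,\dots,v_r\in K\cap L_\phi$ spanning a cone with $v$ in its interior. If all $\im w_i$ are large, then $\sum w_iv_i\in\cT$. We thus obtain a variation on a punctured polydisk with monodromy logarithms $N(v_i)$. By (H2), the weight filtration of $N(\cdot)$ is constant near $v$. It is therefore constant on $K$, and it equals $W$ on $\sigma^\circ$.
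\end{proof}

\subsection{Maximality}
Let $v_1,\dots,v_r\in L_\phi$ be linearly independent and span a cone $\tau$. The \emph{polydisk of $\tau$} is a small polydisk with coordinates $z_i=\e(w_i)$, where $t=\sum w_iv_i$. Suppose a Fourier series converges absolutely at $\im t=y$ and has exponents in $\tau^\vee\cap L_\phi^\vee$. Then it converges on $\cT(y+\tau)$, so it is a convergent power series on this polydisk. If $\tau^\circ$ meets $K$, the tube covering the punctured polydisk meets $\cT$ in a nonempty tube with convex base. We call this intersection the \emph{overlap}.

The next lemma is a form of Koecher's principle.

\begin{lem}\label{lem:koecher}
Suppose that $\tau^\circ$ meets $K$ and that the exponents of $a$ lie in $\tau^\vee$. Suppose also that there is a meromorphic map $\Psi$ from the polydisk of $\tau$ to $Y$ which agrees with $\Phi$ on the overlap. Then $\tau^\circ\subset K$.
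\end{lem}

\begin{proof}
Outside a nowhere dense analytic subset of the polydisk, $\Psi$ is a holomorphic map to $S$. By Lemma~\ref{lem:trivial}, $\Psi^*V$ is the restriction of the local system on $(\Delta^*)^r$ with fiber $H$ and monodromies $\exp N(v_i)$. Its Hodge line is spanned by $\Omega$.

Choose a resolution $P\to\Delta^r$ on which $\Psi$ is holomorphic and the analytic subset becomes a normal crossing divisor. The monodromy is unipotent, so the Deligne extension on $P$ is the pullback of the one on $\Delta^r$. In the frame $\exp(N(t))H$ of this bundle, $\Omega$ is the holomorphic vector $a$. It has no zeros, since $Q(g_0,a)=1$. Hence $\Omega$ generates the Schmid extension of the Hodge line on $P$.

By Theorem~\ref{thm:BBH}, $\Psi^*s/\Omega^k$ is holomorphic on $P$ for every modular form $s$. It is therefore holomorphic on $\Delta^r$. It equals $\hat s$ on the overlap. By uniqueness of Fourier expansions on a tube with convex base, the exponents of $\hat s$ lie in $\tau^\vee$.
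\end{proof}

\begin{prop}\label{prop:max}
The cone $K$ is the largest cone of convergence of $\phi$.
\end{prop}

\begin{proof}
Every rational function on $S$ is a quotient of two homogeneous polynomials in modular forms. So $K$ is a cone of convergence.

Let $C$ be another one, and let $v\in C$. Choose a rational simplicial cone $\tau\subset C\cup\{0\}$ whose interior contains $v$ and meets $\sigma^\circ$. The functions $s/s_0$ pull back to quotients of convergent power series on the polydisk of $\tau$. They define a meromorphic map to $Y$ that agrees with $\Phi$ on the overlap. Lemma~\ref{lem:koecher} gives $v\in K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}
Let $K'$ be the connected component in the statement. It is open, because the condition on $N(v)$ says that all the maps $N(v)^j:\gr^W_{n+j}\to\gr^W_{n-j}$ are bijective. By Proposition~\ref{prop:tube} we have $K\subset K'$. So it suffices to show that no $v\in K'$ lies on $\partial K$.

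Suppose that one does. Choose $v_1,\dots,v_r\in L_\phi$ spanning a simplicial cone $\tau\subset K'\cup\{0\}$ with $v\in\tau^\circ$. Then $\tau^\circ$ meets $K$.

By \eqref{eq:KS}, $F^{n-1}(t)$ is spanned by $\Omega(t)$ and its first derivatives. Since $n\leq4$, the rest of the filtration is determined by $F^p=(F^{n+1-p})^\perp$. So $\psi=\exp(-N(t))F(t)$ is determined by the vectors
\[
a,\qquad N(\ell_i)a+\partial_{\ell_i}a\quad(1\leq i\leq r).
\]
These are holomorphic on the polydisk of $\tau$. Their values at the origin are $a_0$ and $N(\ell_i)a_0$, which are linearly independent, as one sees by pairing with $W_2$. Thus $\psi$ extends holomorphically to the polydisk, with $\psi(0)=F_{\lim}$. By analytic continuation, $\exp(N(t))\psi$ is a horizontal map to the compact dual.

For $v'\in K'$, the operator $N(v')$ is a $(-1,-1)$-morphism of $(W,F_{\lim})$ with weight filtration $W$. The associated Hermitian forms on the primitive pieces are nondegenerate and vary continuously with $v'$. They are positive for $v'\in\sigma^\circ$, hence for all $v'\in K'$. By (H3), we obtain a polarized variation on the punctured polydisk of $\tau$.

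Let $\Gamma_S\backslash\bD$ be the target of the period map of $S$, and let $Z$ be the closure of its image. The period map of the new variation sends the overlap into the closed analytic set $Z$, so its whole image lies in $Z$. By \cite[Thm.~1.9]{BFMT}, such a period map extends holomorphically from $\Delta^r$ to the projective Baily--Borel compactification of $Z$. By hypothesis, $Z$ is birational to $S$. We obtain a meromorphic map $\Delta^r\dashrightarrow Y$ that agrees with $\Phi$ on the overlap. Lemma~\ref{lem:koecher} gives $v\in K$, a contradiction. \qed

\section{Reduction theory}

\subsection{Equivalences}
Let $\phi$ and $\phi'$ be maximally unipotent points. We mark the data of $\phi'$ with primes. Let $u:H\to H'$ be an isometry with $ug_0=g_0'$ and $uW_2=W_2'$. Then $t'(u\omega)=\alpha(t(\omega))$ for an affine map $\alpha(t)=\gamma t+b$, where $\gamma:L\to L'$ is an isomorphism and $b\in L'$.

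\begin{defn}\label{def:equiv}
We call $\alpha$ an \emph{equivalence} from $\phi$ to $\phi'$ if $uN(t)u^{-1}=N'(\gamma t)$ and the identities
\begin{equation}\label{eq:equiv}
u\Omega(t)=\Omega'(\alpha t),\qquad \hat s(t)=\hat s'(\alpha t)
\end{equation}
hold term by term for all modular forms $s$. Let $\Gamma\subset L\rtimes\GL(L)$ be the group of equivalences from $\phi$ to itself, and let $\Gamma_0$ be its linear part.
\end{defn}

The group $\Gamma$ contains $L_\phi$, as one sees by taking $u=\exp N(\ell)$. We choose the same form $s_0$ for equivalent points. An equivalence then satisfies $\gamma K=K'$, $\alpha\cT=\cT'$ and $\Phi'\circ\alpha=\Phi$. By Proposition~\ref{prop:tube}, it also satisfies $uW=W'$. The group $\Gamma$ acts freely on $\cT^\circ$, because $\Phi$ is invariant and \'etale there.

For $t\in\cT^\circ$, let $W_t=\iota_t(W)$. This is a filtration of $V_{\Phi(t)}$.

\begin{lem}\label{lem:criterion}
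Let $t\in\cT^\circ$ and $t'\in\cT'^\circ$ satisfy $\Phi(t)=\Phi'(t')$. Then $W_t=W'_{t'}$ if and only if there is an equivalence $\alpha$ with $\alpha t=t'$. In that case $u=\pm(\iota'_{t'})^{-1}\iota_t$.
\end{lem}

\begin{proof}
Suppose $\alpha$ is an equivalence with $\alpha t=t'$. The isometry $(\iota'_{\alpha x})^{-1}\iota_x$ is constant for $x$ near $t$, and it sends the line $\bC\Omega(x)$ to $\bC u\Omega(x)$. As in Lemma~\ref{lem:trivial}, it equals $\pm u$. Hence $W_t=W'_{t'}$.

Conversely, suppose $W_t=W'_{t'}$. Put $u=\pm(\iota'_{t'})^{-1}\iota_t$, with the sign chosen so that $ug_0=g_0'$. Both $\Phi$ and $\Phi'$ are \'etale at the given points. So there is a local biholomorphism $\beta$ with $\beta(t)=t'$ and $\Phi'\circ\beta=\Phi$. Comparing normalized Hodge lines gives $u\Omega=\Omega'\circ\beta$. It follows that $\beta$ is the affine map $\alpha$ induced by $u$. Since $k$ is even, we also get $\hat s=\hat s'\circ\alpha$ near $t$.

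Thus \eqref{eq:equiv} holds as an identity of functions on $\cT\cap\alpha^{-1}\cT'$, which is a nonempty tube with convex base. Translate by $\ell\in L_\phi\cap\gamma^{-1}L_{\phi'}$. Since the values of $\Omega$ span $H_\bC$, we get
\[
u\exp(N(\ell))u^{-1}=\exp N'(\gamma\ell).
\]
Such $\ell$ span $L_\bR$, so $uN(\cdot)u^{-1}=N'(\gamma\,\cdot)$. Uniqueness of Fourier expansions now shows that \eqref{eq:equiv} holds term by term.
\end{proof}

\subsection{Corners}
Fix a smooth projective compactification $\overline S\subset\bP^q$ of $S$ with simple normal crossing boundary. A \emph{corner} is a point $x$ lying on $r$ boundary branches whose punctured coordinate neighborhood $\phi_x$ is maximally unipotent. There are finitely many corners. We fix a marking at each one, and write $\sigma_x$ for its cone.

\begin{prop}\label{prop:corner}
Let $v\in K$ lie on no rational hyperplane. Then there is a corner $x$ and an equivalence from $\phi$ to $\phi_x$ whose linear part sends $v$ into $\sigma_x$.
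\end{prop}

\begin{proof}
We may assume that no coordinate of $\bP^q$ vanishes on $\overline S$. Write the birational map $Y\dashrightarrow\overline S$ as $(P_0:\dots:P_q)$, where the $P_j$ are homogeneous polynomials of the same degree in modular forms. Let $P_{-1}$ be a homogeneous polynomial in modular forms that vanishes on $Y\setminus S$ but not on $Y$. The expansions $\hat P_j$ are nonzero Fourier series with exponents in $K^\vee\cap L_\phi^\vee$.

\smallskip
\emph{Step 1. We find a limit point in $\overline S$.}
For each $c$, only finitely many $m\in K^\vee\cap L_\phi^\vee$ satisfy $\pair mv\leq c$. Distinct $m$ give distinct values $\pair mv$. So $\hat P_j$ has a unique exponent $m_j$ minimizing $\pair\cdot v$.

For $v'$ near $v$ we have $\pair m{v'}\geq\frac12\pair mv$ on $K^\vee$. So only finitely many exponents can compete with $m_j$, and $m_j$ still minimizes $\pair\cdot{v'}$. Likewise, the order of the numbers $\pair{m_j}{v'}$ does not depend on $v'$ near $v$.

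Choose $v_1,\dots,v_r\in K\cap L_\phi$ spanning a narrow simplicial cone $\tau$ with $v\in\tau^\circ$. On the polydisk of $\tau$, each $\hat P_j$ is a monomial times a unit. One of $\hat P_0,\dots,\hat P_q$ divides all the others. Hence $\Phi$ induces a holomorphic map $\psi:\Delta^r\to\overline S$. Since $\hat P_{-1}$ has no zeros on $(\Delta^*)^r$, we have $\psi((\Delta^*)^r)\subset S$. Put $x=\psi(0)$.

\smallskip
\emph{Step 2. We show that $x$ is a corner.}
Suppose that $c\leq r$ boundary branches pass through $x$, with monodromy logarithms $N_1^x,\dots,N_c^x$. The equation of the $j$th branch pulls back to a unit times $\prod_i z_i^{b_{ij}}$. Here $b_{ij}\geq0$ and $\sum_ib_{ij}>0$. Identifying flat sections along $\psi$, we get
\begin{equation}\label{eq:logs}
N(v_i)=\sum_jb_{ij}N_j^x .
\end{equation}
The $N(v_i)$ are linearly independent. So $c=r$, and the $N_j^x$ form a basis of $N(L_\bQ)$.

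The operator $N(\sum v_i)$ is a positive combination of the $N_j^x$. By (H2) and Proposition~\ref{prop:tube}, it follows that $W^x=W$. The maps $W_2/W_0\to W_0$ induced by the $N_j^x$ are linearly independent, because they are given by a basis of $L_\bQ$. So $x$ is a corner.

\smallskip
\emph{Step 3. We construct the equivalence.}
A point $\psi(z)$ with $z\in(\Delta^*)^r$ close to $0$ lies in the images of both $\Phi$ and $\phi_x$. By Step 2, the two weight filtrations agree there. Lemma~\ref{lem:criterion} gives an equivalence from $\phi$ to $\phi_x$. Its isometry is, up to sign, the identification used in \eqref{eq:logs}. So its linear part sends $\tau$ into $\sigma_x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cone}}
Part (1) follows from Propositions~\ref{prop:tube} and~\ref{prop:max} and the remark after Definition~\ref{def:K}.

By Proposition~\ref{prop:corner}, $\phi$ is equivalent to a corner. For each corner $x$ equivalent to $\phi$, choose one equivalence and use it to regard $\sigma_x$ as a rational cone in $K_+$. Any two equivalences from $\phi$ to $\phi_x$ differ by an element of $\Gamma$. So Proposition~\ref{prop:corner} shows that the cones $\gamma\sigma_x$, for $\gamma\in\Gamma_0$, cover a dense subset of $K$.

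Given $v\in K$, choose a rational polyhedral cone $\Pi\subset K\cup\{0\}$ with $v\in\Pi^\circ$. By the Siegel property, there are only finitely many sets $\gamma\sigma_x\cap\Pi$. They are closed and their union is dense in $\Pi$, so they cover $\Pi$. This proves (2).

The convex hull of the $\sigma_x$ is a rational polyhedral cone in $K_+$ whose translates cover $K$. So $(K,\Gamma_0)$ is of polyhedral type, and (3) follows from Theorem~\ref{thm:Loo}(2). \qed

\section{Construction of the compactification}

\subsection{Embedding the cusps}
We first show that, far out in the tube, the filtration $W_t$ is determined by the point $\Phi(t)$.

\begin{lem}\label{lem:limit}
Let $y\in B\cap L$. Let $t_\nu\in\cT^\circ$ be a sequence with $\im t_\nu\in\nu y+K$, and suppose that $\Phi(t_\nu)$ converges to $x\in\overline S$. Then, after passing to a subsequence, $W_{t_\nu}$ is the fiber of $W^x$ at $\Phi(t_\nu)$.
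\end{lem}

\begin{proof}
By Lemma~\ref{lem:criterion}, moving $t_\nu$ by $\Gamma$ changes neither $\Phi(t_\nu)$ nor $W_{t_\nu}$. By Theorem~\ref{thm:cone}(2), we may therefore assume after passing to a subsequence that
\[
\im t_\nu\in\tau\cap(\nu\gamma_\nu y+K),\qquad\gamma_\nu\in\Gamma_0.
\]
Here $\tau$ is a fixed simplicial cone spanned by $v_1,\dots,v_r\in L_\phi\cap\overline K$.

Write $t=\sum w_iv_i$ and $z_i=\e(w_i)$. Since $|z_i(t_\nu)|\leq1$, we may assume that $z(t_\nu)$ converges to some $z^*\in\bC^r$. Put
\[
I=\{i:z_i^*=0\},\qquad v=\sum_{i\in I}v_i.
\]

We claim that $v\in K$. If not, Lemma~\ref{lem:support} gives a nonzero $\xi\in L^\vee\cap K^\vee$ vanishing on $v$, hence on each $v_i$ with $i\in I$. Then $\pair\xi{\im t_\nu}$ is bounded. But $\gamma_\nu y\in L\cap K$, so
\[
\pair\xi{\im t_\nu}\geq\nu\pair\xi{\gamma_\nu y}\geq\nu.
\]
This contradiction proves the claim.

It follows that $z^*$ has a neighborhood $U\subset\bC^r$ such that $U\cap(\bC^*)^r$ lifts into $\cT(y+K)$. On this tube the functions $\hat s/\hat s_0$ are bounded. So $\Phi$ induces a holomorphic map $U\to Y$, and hence a meromorphic map $U\dashrightarrow\overline S$. Let $U^\circ\subset U\cap(\bC^*)^r$ be the set of points mapping to $S$.

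After shrinking $U$, choose a resolution $\widetilde U\to U$ which is an isomorphism over $U^\circ$, such that $\widetilde U\setminus U^\circ$ is a normal crossing divisor and the map to $\overline S$ is holomorphic. A subsequence of $z(t_\nu)$ converges in $\widetilde U$ to a point $\tilde z$. This point lies over $z^*$ and maps to $x$.

Let $P$ be a small polydisk around $\tilde z$. On the connected set $P\cap U^\circ$, the pullback of $V$ has two filtrations by local systems. One comes from $W$ and the other from $W^x$. Take a disk through $\tilde z$ whose other points lie in $U^\circ$. Its monodromy logarithm is $N(\sum_{i\in I}b_iv_i)$ with all $b_i>0$. This vector lies in $K$, so the weight filtration of the logarithm is $W$ by Proposition~\ref{prop:tube}. The same logarithm is a positive combination of all the monodromy logarithms at $x$, so its weight filtration is also $W^x$. The two filtrations therefore agree on $P\cap U^\circ$, which proves the lemma.
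\end{proof}

\begin{prop}\label{prop:embed}
Let $\phi$ and $\phi'$ be maximally unipotent points, possibly equal. There are $y\in B$ and $y'\in B'$ with the following property. If $t\in\cT(y+K)$ and $t'\in\cT(y'+K')$ satisfy $\Phi(t)=\Phi'(t')\in S$, then $t'=\alpha t$ for an equivalence $\alpha$.
\end{prop}

\begin{proof}
Fix lattice points $y\in B$ and $y'\in B'$. Suppose that the property fails for $(\nu y,\nu y')$ for every $\nu\geq1$, with counterexamples $t_\nu$ and $t'_\nu$. We may assume that $\Phi(t_\nu)=\Phi'(t'_\nu)$ converges to a point $x\in\overline S$. Apply Lemma~\ref{lem:limit} to one sequence and then to the other. Along a subsequence, $W_{t_\nu}$ and $W'_{t'_\nu}$ both equal the fiber of $W^x$. This contradicts Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:glue}
By Theorem~\ref{thm:cone}(2), the maximally unipotent points of $S$ fall into finitely many equivalence classes. Choose representatives $\phi_j$, with data $K_j,\Gamma_j,\Phi_j$. Choose $y_j$ so that Proposition~\ref{prop:embed} holds for all pairs of representatives.

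By Theorem~\ref{thm:cone}(3), Theorem~\ref{thm:cusp} applies to each $(K_j,\Gamma_j)$. Let $X_j$ be a connected open neighborhood of the distinguished point $\infty_j$, and let $X_j^\circ$ be its intersection with $\cT(K_j)/\Gamma_j$. We take $X_j$ so small that $X_j^\circ$ lies in the image of $\cT(y_j+K_j)$. The functions $\hat s/\hat s_0$ are $\Gamma_j$-invariant and bounded on this tube. Since $X_j$ is normal, $\Phi_j$ induces a holomorphic map $X_j\to Y$, which we also call $\Phi_j$. Let $X_j^S$ be the preimage of $S$.

\smallskip
\emph{Step 1. We show that $X_j^S\subset X_j^\circ$.}
Let $x\in X_j^S$. Choose a holomorphic disk $c:\Delta\to X_j^S$ with $c(0)=x$ and $c(\Delta^*)\subset X_j^\circ$. The group $\Gamma_j$ acts freely on $\cT_j^\circ$. So $c|_{\Delta^*}$ lifts to a map $\tilde c$ from the upper half-plane to $\cT_j^\circ$, with $\tilde c(w+1)=\alpha\tilde c(w)$ for some $\alpha\in\Gamma_j$.

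By Lemma~\ref{lem:criterion}, the isometry $u$ of $\alpha$ is, up to sign and inversion, the monodromy of $V$ along $\Phi_j\circ c$. This monodromy is trivial, since the whole disk maps to $S$. As $ug_0=g_0$, we get $u=1$ and $\alpha=1$. Thus $\tilde c$ descends to a map $\Delta^*\to\cT(K_j)$.

For nonzero $\xi\in K_j^\vee$, the function $\pair\xi{\tilde c}$ takes values in the upper half-plane. It therefore extends over the origin, with value in the upper half-plane. Hence $\tilde c$ extends to $\Delta\to\cT(K_j)$, and $x\in X_j^\circ$.

\smallskip
\emph{Step 2. We glue the cusps to $S$.}
By Step 1 and Propositions~\ref{prop:tube} and~\ref{prop:embed}, the maps $\Phi_j:X_j^S\to S$ are open embeddings with pairwise disjoint images. Glue the $X_j$ to $S$ along them, and call the result $\widehat S$.

The graph of the $j$th gluing map is the preimage of the diagonal under $X_j\times S\to Y\times Y$, so it is closed. No points of distinct $X_j$ are identified. Hence $\widehat S$ is Hausdorff. It is a normal analytic space with a holomorphic map to $Y$, and $S$ is a dense Zariski open subset of it.

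\smallskip
\emph{Step 3. We extend the maximally unipotent points.}
Let $\phi$ be a maximally unipotent point of $S$, and let $\alpha$ be an equivalence from $\phi$ to $\phi_j$. Then $\phi=\Phi_j\circ\alpha$ in canonical coordinates, and $\gamma K=K_j$.

Since $\sum\ell_i\in K$, for each $y\in K_j$ we have $\im\alpha(t)\in y+K_j$ once $z$ is close enough to $0$. By Theorem~\ref{thm:cusp}, $\phi(z)$ tends to $\infty_j$ as $z\to0$. By the Riemann extension theorem, $\phi$ extends holomorphically near $0$, with value $\infty_j$ there.

\smallskip
\emph{Step 4. We descend to $M$.}
An element $h\in G$ preserves $V$ and the space of modular forms. So $h\circ\phi_j$ is maximally unipotent, with the same canonical coordinates, cone and group as $\phi_j$. It is equivalent to a unique $\phi_{j'}$, by an affine map $\alpha$ with $\Phi_{j'}\circ\alpha=h\circ\Phi_j$ far out in the tube. This map carries $(K_j,\Gamma_j)$ to $(K_{j'},\Gamma_{j'})$. So $h$ extends to an isomorphism of germs $(\widehat S,\infty_j)\to(\widehat S,\infty_{j'})$.

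Choose neighborhoods of the $\infty_j$ on which all these isomorphisms are defined. Replace $\widehat S$ by the union of $S$ and the $G$-translates of these neighborhoods. Then $G$ acts on $\widehat S$. Put $\widehat M=\widehat S/G$, and let $p_1,\dots,p_\kappa$ be the distinct images of the points $\infty_j$.

The maps $\alpha$ arising from the stabilizer of $\infty_j$ form a group $\Gamma_j^+\subset L_j\rtimes\GL(L_j)$. It preserves $K_j$ and contains $\Gamma_j$ as a normal subgroup of finite index. The germ of $\widehat M$ at the image of $\infty_j$ is the Satake--Baily--Borel cusp of $\cT(K_j)/\Gamma_j^+$. This proves (1).

A maximally unipotent point of $\cM$ lifts to $S$ after a substitution $z_i\mapsto z_i^d$. By Step 3, the lift extends to a map $\Delta^r\to\widehat S$. Its composite with $\widehat S\to\widehat M$ is invariant under multiplying the coordinates by $d$th roots of unity, so it descends to the original polydisk. Each $\infty_j$ is attained by $\phi_j$. This proves (2). Part (3) follows from Step 3 and Proposition~\ref{prop:max}. \qed

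\end{document}
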